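\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}

\numberwithin{equation}{section}

\begin{document}

\title[The maximum principle for the Riesz transform]{The maximum principle for the $s$-Riesz transform when $s=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The $s$-Riesz transform of a positive measure on $\R^d$ with continuous compactly supported density is conjectured to be bounded everywhere by a constant times its maximum on the support. This is known for $d-1\le s<d$, and Eiderman and Nazarov proved it for $0<s<1$. We prove it for $s=1$ in every dimension, with an absolute constant. The result is not a limit of the case $s<1$, where we show that the best constant is comparable to $1/(1-s)$. We also show that the reflectionless measures for the $1$-Riesz transform are the multiples of length on a line.
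\end{abstract}

\maketitle

\section{Introduction and Background}

Let $d\ge2$, $0<s<d$ and $K^s(x)=x/|x|^{1+s}$. We call a finite positive Borel measure $\mu$ on $\R^d$ \emph{admissible} if its potential $\int|x-y|^{-s}d\mu(y)$ is bounded on $\R^d$. This includes all compactly supported measures with bounded density. If $\mu$ is admissible, its $s$-Riesz transform
$$R^s\mu(x)=\int K^s(y-x)\,d\mu(y)$$
converges absolutely at every point, and the growth constant
$$\Theta^s(\mu)=\sup_{x\in\R^d,\,r>0}\frac{\mu(B(x,r))}{r^s}$$
is finite.

This paper concerns the conjectured \emph{maximum principle} for $R^s$ (see \cite{EN}): for all positive measures with compact support and continuous density,
\begin{equation}\label{mp}
\sup_{x\in\R^d}|R^s\mu(x)|\le C\sup_{x\in\supp\mu}|R^s\mu(x)|,
\end{equation}
with $C$ depending only on $d$ and $s$. Let $C(d,s)\in[1,\infty]$ be the best constant. For $s=d-1$ the components of $R^s\mu$ are harmonic off the support, and \eqref{mp} is classical. For $d-1<s<d$ it follows from the maximum principle for the fractional Laplacian, and a variant of it is an essential step in the work of Eiderman, Nazarov and Volberg \cite{ENV}. For $s<d-1$ the equation satisfied by $R^s\mu$ has order greater than two, and these arguments break down. Eiderman and Nazarov \cite{EN} proved \eqref{mp} for $0<s<1$, and for radial measures for all $s$. They also showed that the conjecture is false for signed measures. As far as we know, the literature contains no proof of \eqref{mp} for any $s$ with $1\le s<d-1$. The recent work \cite{OA} on the David--Semmes problem in higher codimension deals with Ahlfors--David regular measures, whereas in \eqref{mp} there is no lower density bound, and the upper one has to be proved.

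For $s\le1$ one can use Melnikov's symmetrization \cite{Me}. For distinct $x,y,z\in\R^d$, put
$$p_s(x,y,z)=K^s(y-x)\cdot K^s(z-x)+K^s(z-y)\cdot K^s(x-y)+K^s(x-z)\cdot K^s(y-z).$$
If $0<s<1$, this is comparable to $\diam\{x,y,z\}^{-2s}$, by a result of Prat \cite{Pr}. Prat and Tolsa \cite{PT} used this fact to rule out non-zero reflectionless measures, which are, roughly, measures whose Riesz transform is constant on their support. Their key step is a variational argument which bounds the potential
$$\iint_{B\times B}p_s(x,y,z)\,d\mu(y)\,d\mu(z)$$
in terms of the density of $\mu$ at the scale of the ball $B$ and above. The bound does not grow with the number of scales inside $B$, while each of these scales contributes a positive amount.

The case $s=1$ is different. Here Melnikov's identity reads
\begin{equation}\label{melnikov}
p_1(x,y,z)=\frac12\,c(x,y,z)^2,\qquad c(x,y,z)=\frac{2\sin\angle(y-x,z-x)}{|y-z|},
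\end{equation}
so scales at which $\mu$ is flat contribute nothing. Moreover, length on a line is reflectionless, and its Riesz transform does not vanish off the line. A proof of \eqref{mp} must therefore tell a line from an arbitrarily thin thickening of it.

We prove the conjecture for this exponent.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $d\ge2$ and every measure $\mu$ on $\R^d$ which is admissible for $s=1$,
$$\Theta^1(\mu)+\sup_{x\in\R^d}|R^1\mu(x)|\le C\,\|R^1\mu\|_{L^\infty(\mu)}.$$
In particular, \eqref{mp} holds for $s=1$.
\end{theorem}

This follows from a local statement: the Riesz transform must oscillate near every ball whose density is comparable to the maximal one.

\begin{theorem}\label{local}
For each $\delta\in(0,1]$ there are $\Lambda,\kappa>0$, depending only on $\delta$, with the following property. If $\mu$ is admissible for $s=1$, $\Theta^1(\mu)\le1$, and $B$ is a ball of radius $r(B)$ with $\mu(B)\ge\delta\,r(B)$, then
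$$\int_{\Lambda B}|R^1\mu-a|^2\,d\mu\ge\kappa\,r(B)\qquad\text{for all }a\in\R^d.$$
\end{theorem}

A related result in codimension one, for balls in which $\mu$ is assumed to be flat, is due to Girela-Sarri\'on and Tolsa \cite{GT}.

We also find the order of the best constant in the theorem of Eiderman and Nazarov. It shows that Theorem \ref{main} cannot be obtained by letting $s\to1$.

\begin{theorem}\label{sharp}
There is an absolute constant $C$ such that, for $d\ge2$ and $0<s<1$,
$$\frac{C^{-1}}{1-s}\le C(d,s)\le\frac{C}{1-s}.$$
\end{theorem}

In Section \ref{secrefl} we describe all reflectionless measures for $R^1$. We do not settle \eqref{mp} for $1<s<d-1$, where $p_s$ changes sign (see \cite{Fa,Pr}).

The proofs rest on a version of the Main Lemma of \cite{PT} which is stable under small errors and which can be applied to selected components of $R^s$. For $s=1$ we use it twice. Applied to all components, it yields a large scale at which $\mu$ is close to a line $L$. Applied to the components normal to $L$, it then shows that their symmetrization is small. These components carry at least half of the curvature of any triangle, and an admissible measure cannot have small curvature.

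\section{Preliminary results}

From now on $0<s\le1$, except in Lemma \ref{example}. We write $K,R,p,\Theta$ for $K^s,R^s,p_s,\Theta^s$. Unless stated otherwise, the constants $C$ and those implicit in $\lesssim$ are absolute. Balls are closed and $B_r=B(0,r)$. We use the cutoffs
$$\vp_r(x)=\min\{1,(2-|x|/r)_+\},\qquad \vp=\vp_1.$$
The differential of $K$ satisfies $\|DK(x)\|\le|x|^{-1-s}$. If $\Theta(\mu)\le1$, then
\begin{equation}\label{growth}
\int_{|y-x|\le r}|y-x|^{1-s}\,d\mu(y)\le r,\qquad
\int_{|y-x|>r}\frac{d\mu(y)}{|y-x|^{1+s}}\le\frac2r.
\end{equation}

Given an orthogonal projection $\Pi$, we define $p^\Pi$ in the same way as $p$, with $K$ replaced by $\Pi K$. When $\Pi$ is the projection onto the span of a unit vector $e$, we write $p^e$. The next lemma is essentially known: see \cite{CMPT,CP} for the first part and \cite{Pr} for the second. We include a proof because the constants matter here.

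\begin{lemma}\label{perm}
Let $x,y,z\in\R^d$ be distinct.
\begin{enumerate}
\item Let $s=1$, and let $e'$ be the orthogonal projection of $e$ onto a two-dimensional subspace containing $y-x$ and $z-x$. Then
\begin{equation}\label{pe}
p^e(x,y,z)=\tfrac12\,|e'|^2\,p(x,y,z).
\end{equation}
Hence $p^\Pi\ge0$ for every $\Pi$, and $p^\Pi\ge p/2$ if the kernel of $\Pi$ is a line.
\item If $0<s<1$, then $p(x,y,z)\ge\frac{1-s}2\diam\{x,y,z\}^{-2s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After a translation, the three points lie in the subspace, which we identify with $\C$. Then $e\cdot K(\zeta)=\re(e'/\zeta)$ for $\zeta\in\C\setminus\{0\}$. Since $2\re\alpha\re\beta=\re(\alpha\beta)+\re(\alpha\bar\beta)$,
$$2p^e(x,y,z)=\re\Bigl(e'^{\,2}\sum\frac1{(y-x)(z-x)}\Bigr)+|e'|^2\sum\re\frac1{(y-x)\overline{(z-x)}},$$
where both sums run over the cyclic permutations of $x,y,z$. The first sum vanishes and the second one is $p(x,y,z)$. This proves \eqref{pe}. Summing over an orthonormal basis of the range of $\Pi$ and using \eqref{melnikov}, we get $p^\Pi\ge0$. If $e$ spans the kernel of $\Pi$, then $p^\Pi=p-p^e\ge p/2$.

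(2) Normalize the longest side of the triangle to have length $1$. Let $a,b$ be the other sides and $\alpha,\beta\in[0,\pi/2]$ the angles opposite to them. Put $u=b^{-s}\cos\alpha$ and $v=a^{-s}\cos\beta$. As $\cos(\alpha+\beta)\le\cos\alpha\cos\beta$,
$$p=u+v-\frac{\cos(\alpha+\beta)}{a^sb^s}\ge u+v-uv=1-(u-1)(v-1).$$
If $u,v\le1$, this is at least $\max\{u,v\}\ge1/2$, because $\min\{\alpha,\beta\}\le\pi/3$. If exactly one of $u,v$ exceeds $1$, it is at least $1$. If both do, we use $t^s-1\le s(t-1)$ and $a+b\ge1$ to get
$$(u-1)(v-1)\le s^2\,\frac{(1-a)(1-b)}{ab}\le s^2.$$
In all cases $p\ge(1-s)/2$.
\end{proof}

For admissible $\mu$ and bounded functions $f,g$, set
$$p^\Pi_\mu(f,g)=\iiint p^\Pi(x,y,z)\,f(x)g(y)g(z)\,d\mu(x)\,d\mu(y)\,d\mu(z),$$
and omit $\Pi$ when it is the identity. Each of the three terms of $p^\Pi$ is absolutely integrable, so Fubini's theorem gives
\begin{equation}\label{identity}
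p^\Pi_\mu(f,g)=\int|\Pi R(g\mu)|^2f\,d\mu+2\int\Pi R(f\mu)\cdot\Pi R(g\mu)\,g\,d\mu.
\end{equation}
This is an integrated form of \cite[Lemma 2.3]{PT}; see also \cite{Ve}. Since $K$ is odd, we also have
\begin{equation}\label{anti}
\int R(f\mu)\,g\,d\mu=-\int R(g\mu)\,f\,d\mu.
\end{equation}

For $s=1$, the following lemma is what distinguishes admissible measures from length on a line. Its proof uses the familiar device of testing the Riesz transform against the field $x$.

\begin{lemma}\label{lower}
If $\mu$ is admissible, $\Theta(\mu)\le1$ and $\mu(B_1)\ge\delta>0$, then $p_\mu(\vp,\vp)\ge c(\delta)$, where $c(\delta)>0$ depends only on $\delta$.
\end{lemma}

\begin{proof}
For $s\le1/2$ this is immediate from Lemma \ref{perm}(2). Let $s>1/2$, $\nu=\vp\mu$ and $t=\delta^2/4$. Every ball of radius $t$ has measure at most $\delta/2$. Therefore
$$\Bigl|\int x\cdot R\nu(x)\,d\nu(x)\Bigr|=\frac12\iint|x-y|^{1-s}\,d\nu(x)\,d\nu(y)\ge\frac{t\,\delta^2}4.$$
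We have $\int|x|^2d\nu\le8$, and $p_\mu(\vp,\vp)=3\int|R\nu|^2d\nu$ by \eqref{identity}. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

Next we show that a bound on the curvature produces a flat scale.

\begin{lemma}\label{flat}
Let $s=1$ and let $\mu\ne0$ be a Radon measure with $\Theta(\mu)\le1$. Let $N\ge4$ be an integer and $A=2N^{N^2+1}$. Suppose that
$$\int\!\!\iint_{B_A\times B_A}p(x,y,z)\,d\mu(y)\,d\mu(z)\,d\sigma(x)\le M$$
for some probability measure $\sigma$ on $B_2$. Then there are $r\in[N^2,A]$ and a line $L$, spanned by a non-zero point of $\supp\mu$, such that
$$\frac1r\int_{B_{2r}}\frac{\dist(y,L)}{|y|}\,d\mu(y)\lesssim\Bigl(\frac{1+M}N\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
The annuli $B_{2r}\setminus B_{2r/N}$, with $r=N^j$ and $2\le j\le N^2+1$, are disjoint. So for one of them, say $D$, the part of the integral with $y,z\in D$ is at most $M/N^2$.

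If $x\in B_2$ and $y\in D$, then $\sin\angle(y,y-x)\le1/N$. By \eqref{melnikov} and the triangle inequality for the sine of the angle between lines,
$$\sin^2\angle(y,z)\lesssim r^2p(x,y,z)+N^{-2}\qquad(x\in B_2,\ y,z\in D,\ y\neq z).$$
We integrate this and apply the Cauchy--Schwarz inequality. Since $\mu(D)\le2r$, we get
$$\iint_{D\times D}\sin\angle(y,z)\,d\mu(y)\,d\mu(z)\lesssim(1+M)^{1/2}\,\frac{r^2}N.$$
If $\mu(D)\ge rN^{-1/2}$, it follows that some $z\in D\cap\supp\mu$ satisfies
$$\int_D\sin\angle(y,z)\,d\mu(y)\lesssim(1+M)^{1/2}\,rN^{-1/2}.$$
Otherwise this inequality holds for every $z\ne0$. Let $L$ be the span of $z$. Then $\sin\angle(y,z)=\dist(y,L)/|y|$, and it remains to note that $\mu(B_{2r/N})\le2r/N$.
\end{proof}

To compare $R(\vp_r\mu)$ with $R\mu$, we define, for $r>0$ and $x\in B_{4r}$,
\begin{align*}
E_r(x)={}&\int_{B_{8r}}K(y-x)\bigl(\vp_r(y)-\vp_r(x)\bigr)\,d\mu(y)\\
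&-\vp_r(x)\int_{B_{8r}^c}\bigl(K(y-x)-K(y)\bigr)\,d\mu(y).
\end{align*}
If $\mu$ is admissible, then on $B_{4r}$
\begin{equation}\label{cutoff}
R(\vp_r\mu)=\vp_r\,(R\mu-c_r)+E_r,\qquad\text{where }c_r=\int_{B_{8r}^c}K\,d\mu.
\end{equation}

\begin{lemma}\label{error}
Let $\mu$ be a Radon measure with $\Theta(\mu)\le1$. Then
$$|E_r(y)|\lesssim1\quad\text{and}\quad|E_r(y)-E_r(x)|\lesssim\frac{|y-x|}r\qquad(x\in B_{r/4},\ y\in B_{4r}).$$
\end{lemma}

\begin{proof}
The first bound follows from \eqref{growth}, as $\vp_r$ is $r^{-1}$-Lipschitz. It implies the second one when $|y|>r/2$. If $x,y\in B_{r/2}$, then
\begin{equation}\label{difference}
E_r(y)-E_r(x)=-\int\bigl(1-\vp_r(z)\bigr)\bigl(K(z-y)-K(z-x)\bigr)\,d\mu(z),
\end{equation}
and we apply \eqref{growth} again.
\end{proof}

The last lemma reduces \eqref{mp} to an estimate for $\Theta(\mu)$. It is a Cotlar type inequality, and the choice of a doubling ball follows \cite{NTV}.

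\begin{lemma}\label{cotlar}
If $\mu$ is admissible, then $|R\mu(x)|\le\|R\mu\|_{L^\infty(\mu)}+C\,\Theta(\mu)$ for all $x\in\R^d$.
\end{lemma}

\begin{proof}
We may assume that $x=0$ and $\Theta(\mu)=1$. Given $t>0$, let $k\ge0$ be the least integer for which $r=2^kt$ satisfies $0<\mu(B_{2r})\le4\mu(B_r)$. It exists because $\mu$ is finite. Then $\mu(B_{2^jt})\le4^{j-k}r^s$ for $0\le j\le k$, and so
$$\int_{t<|y|\le8r}\frac{d\mu(y)}{|y|^s}\lesssim1+\sum_{j=0}^k4^{j-k}\,2^{(k-j)s}\lesssim1.$$
By \eqref{anti}, $\int R(\vp_r\mu)\vp_r\,d\mu=0$. Inserting \eqref{cutoff}, we find
$$|c_r|\le\|R\mu\|_{L^\infty(\mu)}+C\,\frac{\mu(B_{2r})}{\mu(B_r)}\le\|R\mu\|_{L^\infty(\mu)}+4C.$$
These two estimates bound $\int_{|y|>t}K\,d\mu$. Now let $t\to0$.
\end{proof}

\section{The main Lemma}

\begin{mlemma}\label{mainlemma}
Let $\mu$ be admissible, with $\Theta(\mu)\le1$ and $\mu(B_1)\ge\delta>0$. Let $a\in\R^d$ and $h=|R\mu-a|$, and suppose that $\ve=\bigl(\int_{B_2}h^2d\mu\bigr)^{1/2}\le1$. Then, for every orthogonal projection $\Pi$ and every $r\ge8$,
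\begin{equation}\label{mainest}
p^\Pi_\mu(\vp,\vp_r)\lesssim\int_{B_{2r}}\Bigl(h(x)+\ve+\frac{1+|\Pi x|}r\Bigr)\frac{d\mu(x)}{(1+|x|)^s},
\end{equation}
with a constant that depends only on $\delta$.
\end{mlemma}

By \eqref{identity}, the left side is the first variation of the functional $\nu\mapsto\int|\Pi R\nu|^2d\nu$ at $\vp_r\mu$, in the direction $\vp\mu$. The idea of estimating such a variation by the influence of the mass outside a large ball comes from \cite{PT}. The additional point here is the factor $|\Pi x|$, which makes this influence small when $\mu$ is concentrated near the kernel of $\Pi$.

\begin{proof}
In this proof, constants may depend on $\delta$. Put
$$u=\Pi R(\vp\mu),\qquad w=\Pi R(\vp_r\mu),\qquad m=\int\vp\,d\mu,\qquad\bar w=\frac1m\int w\,\vp\,d\mu.$$
Then $\delta\le m\le2$, and $\int u\,\vp_r\,d\mu=-m\bar w$ by \eqref{anti}. Thus \eqref{identity} can be written as
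\begin{equation}\label{variation}
p^\Pi_\mu(\vp,\vp_r)=\int|w-\bar w|^2\vp\,d\mu-m|\bar w|^2+2\int u\cdot(w-\bar w)\,\vp_r\,d\mu.
\end{equation}

We first estimate $u$. With $b_t=c_t-a$, formula \eqref{cutoff} reads
\begin{equation}\label{cutoff2}
R(\vp_t\mu)=\vp_t\,(R\mu-a)-\vp_t\,b_t+E_t\qquad\text{on }B_{4t}.
\end{equation}
Take $t=1$ and integrate against $\vp\,d\mu$. The left side gives zero, so $|b_1|\lesssim1$. Hence $|u|\le h\chi_{B_2}+C$ on $B_4$. For $|x|>4$ and $y\in B_2$ we have $|\Pi K(y-x)|\lesssim(1+|\Pi x|)\,|x|^{-1-s}$. Altogether,
\begin{equation}\label{u}
|u(x)|\lesssim h(x)\chi_{B_2}(x)+\frac{1+|\Pi x|}{(1+|x|)^{1+s}}\qquad(x\in\R^d).
\end{equation}

Next we estimate $w-\bar w$. Since $\vp_r=1$ on $B_2$, \eqref{cutoff2} and Lemma \ref{error} give
$$\bigl|\bar w+\Pi b_r-\Pi E_r(0)\bigr|\lesssim\ve+\frac1r.$$
In particular $|\Pi b_r|\le|\bar w|+C$. Using \eqref{cutoff2} and Lemma \ref{error} once more, we obtain
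\begin{equation}\label{w}
|w(x)-\bar w|\lesssim h(x)+\ve+\frac{1+|x|}r+\bigl(1-\vp_r(x)\bigr)(1+|\bar w|)\qquad(x\in B_{2r}).
\end{equation}

The last term in \eqref{w} vanishes on $B_2$. Therefore
\begin{equation}\label{near}
\int|w-\bar w|^2\vp\,d\mu+\int_{B_2}h\,|w-\bar w|\,d\mu\lesssim\Bigl(\ve+\frac1r\Bigr)^2\lesssim\ve+\frac1r.
\end{equation}
For the second term in \eqref{u}, we use \eqref{w} and $1-\vp_r(x)\le|x|/r$ to get
$$\int_{B_{2r}}\frac{1+|\Pi x|}{(1+|x|)^{1+s}}\,|w-\bar w|\,d\mu
\lesssim\int_{B_{2r}}\frac{h+\ve}{(1+|x|)^s}\,d\mu+(1+|\bar w|)\,\tau,$$
where
$$\tau=\frac1r\int_{B_{2r}}\frac{1+|\Pi x|}{(1+|x|)^s}\,d\mu(x)\le3.$$
We have no bound for $\bar w$, but the negative term in \eqref{variation} absorbs it:
$$C|\bar w|\,\tau-m|\bar w|^2\lesssim\tau^2\lesssim\tau.$$
Finally, $\ve+1/r$ is dominated by the part of the integral in \eqref{mainest} over $B_1$. So \eqref{mainest} follows from \eqref{variation}, \eqref{u}, \eqref{near} and the estimates above.
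\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{local}]
Constants may again depend on $\delta$. After translating and rescaling, $B=B_1$. Let $N$ be a large integer and $A=2N^{N^2+1}$. Suppose that $h=|R\mu-a|$ satisfies
\begin{equation}\label{small}
\int_{B_{2A}}h^2\,d\mu\le N^{-8}.
\end{equation}
We will show that this is impossible once $N$ is large enough in terms of $\delta$. The theorem then holds with $\Lambda=2A$ and $\kappa=N^{-8}$.

Let $N^2\le r\le A$. By the growth condition and the Cauchy--Schwarz inequality,
$$\int_{B_{2r}}\frac{d\mu(x)}{1+|x|}\lesssim\log r\lesssim N^3,\qquad\int_{B_{2r}}\frac{h(x)}{1+|x|}\,d\mu(x)\lesssim N^{-4}.$$
Also $\ve\le N^{-4}$ and $r^{-1}\log r\lesssim N^{-1}$. Thus Main Lemma \ref{mainlemma} gives, for every $\Pi$,
\begin{equation}\label{twice}
p^\Pi_\mu(\vp,\vp_r)\lesssim\frac1N+\frac1r\int_{B_{2r}}\frac{|\Pi x|}{|x|}\,d\mu(x)\qquad(N^2\le r\le A).
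\end{equation}

First take $\Pi$ to be the identity and $r=A$. We get $p_\mu(\vp,\vp_A)\lesssim1$. So Lemma \ref{flat} applies, with $\sigma=\vp\mu/\int\vp\,d\mu$ and $M\lesssim1$. Let $r$ and $L$ be as in that lemma.

Now take $\Pi$ to be the projection onto $L^\perp$, so that $|\Pi x|=\dist(x,L)$. By Lemma \ref{perm}(1) and \eqref{twice},
$$p_\mu(\vp,\vp)\le2\,p^\Pi_\mu(\vp,\vp)\le2\,p^\Pi_\mu(\vp,\vp_r)\lesssim N^{-1/2}.$$
For large $N$ this contradicts Lemma \ref{lower}, and so \eqref{small} fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\Theta(\mu)=1$. Choose a ball with $\mu(B)\ge r(B)/2$. Theorem \ref{local}, with $\delta=1/2$ and $a=0$, gives
$$\kappa\,r(B)\le\int_{\Lambda B}|R\mu|^2\,d\mu\le\Lambda\,r(B)\,\|R\mu\|^2_{L^\infty(\mu)}.$$
Hence $\Theta(\mu)\lesssim\|R\mu\|_{L^\infty(\mu)}$, and Lemma \ref{cotlar} completes the proof.
\end{proof}

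We turn to Theorem \ref{sharp}. The constant in \eqref{mp} blows up to the left of every integer $k\le d-1$, and it costs nothing to prove this in general.

\begin{lemma}\label{example}
Let $1\le k\le d-1$ be an integer and $k-\frac12\le s<k$. Then $C(d,s)\gtrsim1/(k-s)$, with a constant depending only on $k$.
\end{lemma}

\begin{proof}
Constants may depend on $k$. View $\R^k$ as the span of the first $k$ coordinate vectors, and let $\nu$ be the measure on $\R^k$ with density $g(y)=(1-|y|^2)_+$. For $x\in\R^k$,
$$R\nu(x)=\frac12\int_{\R^k}K(y)\bigl(g(y+x)-g(y-x)\bigr)\,dy,$$
and $|g(y+x)-g(y-x)|\le4|x||y|$. So $|R\nu(x)|\lesssim|x|$ if $|x|\le2$. If $|x|>2$, then clearly $|R\nu(x)|\lesssim|x|^{-1/2}$.

Let $n=\lfloor1/(k-s)\rfloor$, and let $\mu$ be the measure on $\R^k$ with density $\sum_{j=1}^n2^{j(k-s)}g(2^jy)$. Then
$$|R\mu(x)|\le\sum_{j=1}^n|R\nu(2^jx)|\lesssim1\qquad(x\in\R^k).$$
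The density of $\mu$ is at least $3n/4$ where $|y|\le2^{-n-1}$. At the point $X=2^{-n}e_d$, the last component of $R\mu$ therefore gives
$$|R\mu(X)|\ge\int\frac{2^{-n}}{|y-X|^{1+s}}\,d\mu(y)\gtrsim n\,2^{-n(k-s)}\ge\frac n2.$$

Since $\mu$ has bounded density on $\R^k$ and $s<k$, the function $R\mu$ is continuous on $\R^d$. Hence, if we convolve $\mu$ with a smooth probability density of sufficiently small support, the Riesz transform of the new measure is still $\lesssim1$ on its support and $\gtrsim n$ at $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The lower bound follows from Lemma \ref{example} if $s\ge1/2$, and from $C(d,s)\ge1$ otherwise.

For the upper bound, normalize an admissible measure $\mu$ so that $\Theta(\mu)=1$ and $\mu(B_1)\ge1/2$. Put $\lambda=\|R\mu\|_{L^\infty(\mu)}$. By Lemma \ref{cotlar}, it suffices to prove that $\lambda\gtrsim1-s$. We may assume that $\lambda\le1/2$.

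Let $\eta\in(0,1)$ be a small absolute constant. Let $r=2^n$, where $n\ge3$ is the least integer such that $\mu(B_{2r})\le\eta\,r^s$. By minimality, and because $\mu(B_1)\ge1/2$,
\begin{equation}\label{thick}
\mu(B_t)\ge\frac\eta{32}\,t^s\qquad(1\le t\le2r).
\end{equation}
Write $S=\int_{B_{2r}}(1+|x|)^{-s}d\mu(x)$. Lemma \ref{lower} and Main Lemma \ref{mainlemma}, with $a=0$, give
$$1\lesssim p_\mu(\vp,\vp_r)\lesssim\lambda S+\frac{\mu(B_{2r})}{r^s}\le\lambda S+\eta.$$
Fix $\eta$ so small that the last term can be absorbed. Then
\begin{equation}\label{absorbed}
1\lesssim p_\mu(\vp,\vp_r)\lesssim\lambda S.
\end{equation}
If $S\le4$, we are done. Otherwise, we restrict the triple integral to $x\in B_1$, $y\in B_r$ and $|z|\le\max\{1,|y|\}$. By Lemma \ref{perm}(2) and \eqref{thick},
$$p_\mu(\vp,\vp_r)\gtrsim(1-s)\int_{B_r}\frac{d\mu(y)}{(1+|y|)^s}\ge(1-s)(S-2)\ge\frac{1-s}2\,S.$$
Comparing this with \eqref{absorbed}, we get $\lambda\gtrsim1-s$.
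\end{proof}

\section{Reflectionless measures for the $1$-Riesz transform}\label{secrefl}

In this section $s=1$ and $\mu$ is a Radon measure with $\Theta(\mu)<\infty$, which need not be finite or admissible. For compactly supported Lipschitz functions $f,\psi$, set
$$\langle R(f\mu),\psi\rangle=\frac12\iint K(y-x)\bigl(f(y)\psi(x)-f(x)\psi(y)\bigr)\,d\mu(x)\,d\mu(y).$$
The integrand is bounded and compactly supported. We call $\mu$ \emph{reflectionless} if
$$\lim_{r\to\infty}\langle R(\vp_r\mu),\psi\rangle=0\qquad\text{whenever }\int\psi\,d\mu=0.$$
This is the condition used in \cite{JN2,PT}; we do not assume any $L^2(\mu)$ bound.

\begin{theorem}\label{lines}
Every reflectionless measure for the $1$-Riesz transform in $\R^d$ has the form $c\,\HH^1|_L$, where $c\ge0$ and $L$ is a line.
\end{theorem}

For Ahlfors--David regular measures in the plane this is due to Jaye and Nazarov \cite{JN1}. Chen, Liu and Liu \cite{CLL} proved rigidity for reflectionless measures that are assumed to be flat outside a bounded set. The analogous question for integers $s\ge2$ is discussed in \cite{To}.

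\begin{proof}
We may assume that $\Theta(\mu)\le1$ and $\mu(B_1)>0$. We will repeat the computation of the Main Lemma at points of $\R^{d+1}\setminus\R^d$, which avoids principal values.

\smallskip\noindent
\emph{Step 1.} For each $r\ge8$ there is $b_r\in\R^d$ such that $w_r=E_r-\vp_rb_r$ satisfies
\begin{equation}\label{weak}
\langle R(\vp_r\mu),\psi\rangle=\int w_r\,\psi\,d\mu
\end{equation}
for all Lipschitz $\psi$ supported in $B_{4r}$. Indeed, for $\rho\ge8r$,
$$\langle R(\vp_r\mu),\psi\rangle-\langle R(\vp_\rho\mu),\vp_r\psi\rangle
=\iint K(y-x)\bigl(\vp_r(y)-\vp_r(x)\bigr)\vp_\rho(y)\psi(x)\,d\mu(y)\,d\mu(x).$$
As $\rho\to\infty$, the right side equals $\int(E_r-\vp_rc_{r,\rho})\psi\,d\mu+o(1)$, where $c_{r,\rho}=\int_{B_{8r}^c}K\vp_\rho\,d\mu$. Since $\mu$ is reflectionless,
$$\langle R(\vp_\rho\mu),\vp_r\psi\rangle=a_\rho\int\vp_r\psi\,d\mu+o(1),\qquad a_\rho=\frac{\langle R(\vp_\rho\mu),\vp\rangle}{\int\vp\,d\mu}.$$
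The choice $\psi=\vp$ shows that $c_{r,\rho}-a_\rho$ has a limit $b_r$, and \eqref{weak} follows.

\smallskip\noindent
\emph{Step 2.} Identify $\R^d$ with $\R^d\times\{0\}$. Let $e\in\R^d$ be a unit vector, and let $X=(x,t)$, with $x\in B_2$ and $0<t\le1$. Put
$$\omega_r=e\cdot w_r,\quad W_r(X)=e\cdot R(\vp_r\mu)(X),\quad V_r(X)=W_r(X)-\omega_r(x).$$
The function $k(y)=e\cdot K(X-y)$ is Lipschitz on $\R^d$, and $\int k\vp_r\,d\mu=-W_r(X)$. By the definition of $p^e$ and \eqref{weak},
\begin{align*}
\iint p^e(X,y,z)&\vp_r(y)\vp_r(z)\,d\mu(y)\,d\mu(z)=W_r(X)^2+2\,e\cdot\langle R(\vp_r\mu),k\vp_r\rangle\\
&=V_r(X)^2-\omega_r(x)^2+2\int k(y)\bigl(\omega_r(y)-\omega_r(x)\bigr)\vp_r(y)\,d\mu(y).
\end{align*}
Lemma \ref{error} gives $|e\cdot b_r|\le|\omega_r(x)|+C$. Consequently, for $y\in B_{2r}$,
$$|k(y)|\,|\omega_r(y)-\omega_r(x)|\lesssim|k(y)|\,\frac{|y-x|}r\,(1+|\omega_r(x)|)\lesssim\frac{1+|e\cdot y|}{r(1+|y|)}\,(1+|\omega_r(x)|).$$

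By \eqref{difference}, the function $w_r-w_8-R((\vp_r-\vp_8)\mu)$ is constant on $B_2$. Testing with $\vp$ in \eqref{weak} shows that the constant is zero. Thus, by \eqref{growth},
$$|V_r(X)-V_8(X)|\le\bigl|R((\vp_r-\vp_8)\mu)(X)-R((\vp_r-\vp_8)\mu)(x)\bigr|\lesssim t.$$
Absorbing $|\omega_r(x)|$ as in the Main Lemma, we arrive at
\begin{equation}\label{offsupport}
\iint_{B_r\times B_r}p^e(X,y,z)\,d\mu(y)\,d\mu(z)\le\bigl(|V_8(X)|+Ct\bigr)^2+\frac Cr\int_{B_{2r}}\frac{1+|e\cdot y|}{1+|y|}\,d\mu(y).
\end{equation}

\smallskip\noindent
\emph{Step 3.} Take $X=(0,1)$ in \eqref{offsupport}, sum over an orthonormal basis of $\R^d$, and let $r\to\infty$. By Lemma \ref{perm}(1), applied in $\R^{d+1}$,
$$\iint p(X,y,z)\,d\mu(y)\,d\mu(z)<\infty.$$
So Lemma \ref{flat} applies in $\R^{d+1}$, with $\sigma=\delta_X$, for every $N$. It provides radii $r_N\to\infty$ and lines $L_N\subset\R^d$. Along a subsequence, $L_N$ converges to a line $L_\infty$.

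Let $e\in\R^d$ be a unit vector orthogonal to $L_\infty$. The last term of \eqref{offsupport} tends to zero along this subsequence. Hence, for all $x\in B_2$ and $0<t\le1$,
\begin{equation}\label{limit}
\iint p^e\bigl((x,t),y,z\bigr)\,d\mu(y)\,d\mu(z)\le\bigl(|V_8(x,t)|+Ct\bigr)^2.
\end{equation}
By antisymmetry, dominated convergence and \eqref{weak}, $\int V_8(x,t)\vp(x)\,d\mu(x)\to0$ as $t\to0$. Since $V_8(\cdot,t)$ is real and continuous on $B_2$, there are points $x_t\in B_2$ with $V_8(x_t,t)\to0$. Let $x_*$ be an accumulation point of $x_t$ as $t\to0$. By \eqref{limit}, Fatou's lemma and continuity,
$$p^e(x_*,y,z)=0\qquad\text{for all distinct }y,z\in\supp\mu\setminus\{x_*\}.$$

Suppose that $\supp\mu$ is not contained in a line. Then for each $y\in\supp\mu\setminus\{x_*\}$ there is $z\in\supp\mu$ with $p(x_*,y,z)>0$, and \eqref{pe} forces $e\cdot(y-x_*)=0$. So $e\cdot y$ is constant on $\supp\mu$ for every $e\perp L_\infty$. But this places $\supp\mu$ on a line, a contradiction.

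\smallskip\noindent
\emph{Step 4.} Identify the line carrying $\mu$ with $\R$. Then $d\mu=f\,dy$ with $f$ bounded. On the upper half-plane, consider
$$F(\zeta)=\int\Bigl(\frac1{y-\zeta}-\frac y{1+y^2}\Bigr)f(y)\,dy.$$
It converges to its boundary values in $L^2_{\rm loc}$, and $\im F=\pi f$ on $\R$. The reflectionless property says that $\re F$ equals a constant $a$ almost everywhere on $\{f>0\}$. Therefore $(F-a)^2$ has real boundary values, attained in $L^1_{\rm loc}$, and it extends by reflection to an entire function. We have
$$|F(\zeta)|\lesssim\log(2+|\zeta|)+\log^+\frac1{\im\zeta},$$
so by the mean value property this entire function is $O(\log^2|\zeta|)$ at infinity. It is thus constant, and so are $F$ and $f$.
\end{proof}

\end{document}
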